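\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}

\newtheorem{Theorem}{Theorem}
\newtheorem{Proposition}{Proposition}
\newtheorem{Lemma}{Lemma}
\newtheorem{Corollary}{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dir}{\operatorname{dir}}
\newcommand{\norm}[1]{\lVert#1\rVert}

\title{\textbf{The Dirichlet Spectrum of an Algebraic Curve}}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $n\ge2$, and consider a real arc of an irreducible algebraic curve in $n$-space which is defined over $\overline{\Q}$ and lies in no hyperplane. For an arbitrary norm, we prove that every value allowed by Dirichlet's theorem is the Dirichlet constant of a totally irrational point of the arc. Every uniform exponent slightly above the Dirichlet exponent is attained as well, with any prescribed constant. All these level sets have positive Hausdorff dimension. In particular, the Dirichlet spectrum of the Veronese curve is $[0,1]$, and the spectra of the exponents $\widehat w_n$ and $\widehat\lambda_n$ contain an interval for every $n\ge2$.
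\end{abstract}

\section{Introduction}

Terms are set in bold where they are defined. Fix $n\ge2$ and a norm $\norm{\cdot}$ on $\R^n$. For $y\in\R^n$ put
\begin{align*}
\psi_y(Q)&:=\min\{\norm{qy-p}\;:\;(q,p)\in\Z\times\Z^n,\ 1\le q\le Q\},\\
\psi^*_y(Q)&:=\min\{|p_0+p\cdot y|\;:\;(p_0,p)\in\Z\times\Z^n,\ 0<\norm{p}\le Q\},
\end{align*}
and
\[
\dir_\lambda(y):=\limsup_{Q\to\infty}Q^{\lambda}\psi_y(Q),\qquad
\dir^*_w(y):=\limsup_{Q\to\infty}Q^{w}\psi^*_y(Q).
\]
The numbers $\dir_{1/n}(y)$ and $\dir^*_n(y)$ are the simultaneous and dual \textbf{Dirichlet constants} of $y$. Let $\gamma$ and $\gamma^*$ be their suprema over $\R^n$. For the maximum norm $\gamma=\gamma^*=1$. If $(q_k,p_k)$ are the best approximations of an irrational vector $y$, then $\dir_{1/n}(y)=\limsup_k\norm{\beta_k}$, where $\beta_k=q_{k+1}^{1/n}(q_ky-p_k)$ are the long displacement vectors of \cite{A}.

The \textbf{uniform exponents} $\widehat\lambda(y)$ and $\widehat w(y)$ are the suprema of the $\lambda$ and $w$ for which $\dir_\lambda(y)$ and $\dir_w^*(y)$ are finite. We call $y$ \textbf{totally irrational} if it lies on no rational affine hyperplane. The \textbf{Dirichlet spectrum} of a subset of $\R^n$ is the set of values of $\dir_{1/n}$ at its totally irrational points.

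The spectrum of the whole space is understood. Akhunzhanov and Shatskov \cite{AS} proved that it is $[0,\gamma]$ for the Euclidean plane, and Schleischitz \cite{Sch1} proved the same for the maximum norm. Agin \cite{A} showed that it contains an interval for every norm on the plane. Finally, Agin and Weiss \cite{AW} obtained $[0,\gamma]$ for every norm and every $n\ge2$, together with versions for matrices and for larger exponents. They use a construction of Khintchine, in which a point slides along one rational hyperplane until it meets the next.

On a curve there is no room to slide, since the intersections with rational hyperplanes are isolated points. For this reason the constructions of singular vectors on manifolds by Kleinbock, Moshchevitin and Weiss \cite{KMW} require dimension at least two. Yet curves are the classical setting for uniform approximation, going back to Davenport and Schmidt \cite{DS1,DS2}. The main example is the Veronese curve $(\xi,\xi^2,\dots,\xi^n)$, whose uniform exponents are denoted $\widehat\lambda_n(\xi)$ and $\widehat w_n(\xi)$. Determining their \textbf{spectra}, the sets of values at transcendental $\xi$, is a long-standing problem; see \cite{B}.

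By Shah's equidistribution theorem \cite{Sh}, almost every point of an analytic curve lying in no hyperplane has Dirichlet constant $\gamma$. On the parabola, Roy \cite{R1} found the largest value $(3+\sqrt5)/2$ of $\widehat w_2$. Bugeaud and Laurent \cite{BL} found uncountably many values, and Roy \cite{R2} proved that the values are dense in $[2,(3+\sqrt5)/2]$. See \cite{R3} for other conics, \cite{M} for recent work on $(\xi,\xi^3)$, and \cite{Sch2} for upper bounds on $\widehat w_n$. None of these results determines the Dirichlet spectrum of a curve.

By an \textbf{arc} we mean the image of an injective $C^2$ map $\phi:J\to\R^n$, where $J$ is a non-degenerate compact interval and $\phi'$ has Euclidean length $1$. Our main result is as follows.

\begin{Theorem}\label{T1}
Let $n\ge2$. Let $\cA\subset\R^n$ be an arc of an irreducible algebraic curve which is defined over $\overline{\Q}$ and is not contained in an affine hyperplane. Then there is $\delta>0$ such that, for every norm, each of the following conditions holds on a set of totally irrational $y\in\cA$ of Hausdorff dimension at least $\delta$.
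\begin{enumerate}[(A)]
\item $\dir_{1/n}(y)=c$, for any given $c\in[0,\gamma]$.
\item $\dir^*_{n}(y)=c$, for any given $c\in[0,\gamma^*]$.
\item $\dir_{\lambda}(y)=c$, for any given $\lambda\in(\frac1n,\frac1n+\delta]$ and $c\in[0,\infty]$.
\item $\dir^*_{w}(y)=c$, for any given $w\in(n,n+\delta]$ and $c\in[0,\infty]$.
\end{enumerate}
The same is true for Lebesgue almost every translate of an arbitrary arc.
\end{Theorem}

\noindent\textbf{Remark 1.} The ranges in (A) and (B) are best possible. In (C) and (D) some upper bound on the exponent is necessary, since for instance $\widehat w_n\le 2n-1$ at transcendental numbers \cite{DS1}. We make no attempt to optimise $\delta$.

\medskip
\noindent\textbf{Remark 2.} Algebraicity is used only to verify one Diophantine property of the points where $\cA$ meets rational hyperplanes (Proposition \ref{P1}). We do not know whether Theorem \ref{T1} holds for every analytic arc lying in no hyperplane.

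\begin{Corollary}
For $\cA$ as in Theorem \ref{T1} and any norm, the Dirichlet spectrum of $\cA$ is $[0,\gamma]$, the same as that of $\R^n$. The values of $\widehat\lambda$ and of $\widehat w$ at totally irrational points of $\cA$ contain $[\frac1n,\frac1n+\delta]$ and $[n,n+\delta]$ respectively. \qed
\end{Corollary}

\begin{Corollary}
Let $n\ge2$. For every $c\in[0,1]$ there is a transcendental number $\xi$ with
\[
\limsup_{H\to\infty}\ H^n\min_{P}|P(\xi)|=c,
\]
where $P$ ranges over the non-zero integer polynomials of degree at most $n$ and height at most $H$. Moreover, there is $\delta_n>0$ such that the spectrum of $\widehat w_n$ contains $[n,n+\delta_n]$ and the spectrum of $\widehat\lambda_n$ contains $[\frac1n,\frac1n+\delta_n]$.
\end{Corollary}

\begin{proof}
Apply Theorem \ref{T1} to the maximum norm and the arc $0\le\xi\le\frac13$ of the Veronese curve. There, if $|P(\xi)|<\frac12$, the height of $P$ is attained by a non-constant coefficient. A set of positive dimension contains transcendental numbers.
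\end{proof}

The proof rests on the following observation. Suppose that a rational hyperplane $L$ crosses the curve at a small angle. Close to the crossing, the values of the other integer forms divided by the value of $L$ wind rapidly around an $n$-dimensional torus. Hence a tiny piece of the curve imitates an $n$-dimensional family of lattices, in which there is room to slide. The small angle keeps the trajectory far out in the cusp until the imitation begins. We use the extra room to produce one excursion of prescribed height, and to end at a new crossing with a small angle.

The intermediate value argument on a rational hyperplane in Lemma \ref{Lamb} is that of \cite{AW}, made quantitative. Kronecker's theorem already appears, in a different role, in the planar construction of \cite{A}. Lemma \ref{Lint} is an interval result in the spirit of Evertse and Ferretti \cite{EF}; compare also \cite{AB}.

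\section{Reducing Theorem 1 to Theorem 2}

Put $N=n+1$, and let $|\cdot|$ be the Euclidean norm or the corresponding operator norm. We write vectors of $\R^N$ as $v=(v_0,\bar v)\in\R\times\R^n$, and regard them as affine functions $v(y)=v_0+\bar v\cdot y$. Let $X$ be the space of unimodular lattices in $\R^N$, and $\lambda_1(\Lambda)$ the Euclidean length of a shortest non-zero vector of $\Lambda$. Define
\[
u(y)v:=(v(y),\bar v),\qquad g_tv:=(e^{nt}v_0,e^{-t}\bar v),\qquad \Lambda_y:=u(y)\Z^N .
\]
Then $g_tu(y)g_{-t}=u(e^{Nt}y)$.

A \textbf{gauge} is a function $f:X\to(0,\infty)$ such that, for some constant $C_f$, all $\Lambda\in X$ and all $h\in SL_N(\R)$ with $|h-I|\le\frac12$,
\begin{equation}\label{gauge}
|\log f(h\Lambda)-\log f(\Lambda)|\le C_f|h-I|,\qquad f(\Lambda)\le C_f\lambda_1(\Lambda)^{1/n}.
\end{equation}
By Mahler's criterion $f$ has a maximum, which we denote by $\Delta_f$.

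Fix an arc $\phi:J\to\R^n$. For $P\in\R^N$ write
\[
P[s]:=P(\phi(s)),\qquad P'[s]:=\bar P\cdot\phi'(s).
\]
A \textbf{crossing} is a pair $(L,s)$ with $0\ne L\in\Z^N$, $s\in J$ and $L[s]=0$. Its \textbf{angle} is $|L'[s]|/|\bar L|$. Put
\[
\psi_{L,s}(B):=\inf\{|P[s]|\;:\;P\in\Z^N\setminus\Q L,\ |P|\le B\}.
\]
A number $Q$ is \textbf{$\eps$-regular} for $(L,s)$ if $\psi_{L,s}(B)\ge B^{-(n-1)-\eps}$ for all $B\in[Q,Q^2]$.

We call $\phi$ a \textbf{Roth arc} if there is a coset $\cL=L_0+M\Z^N$, with $M\ge1$, having the following property. For each $\eps\in(0,1)$ there is $A>1$ such that, for every crossing $(L,s)$ with $L\in\cL$ and every $B\ge\max(|L|,2)$, the interval $[B,B^A]$ contains an $\eps$-regular number.

\begin{Proposition}\label{P1}
The algebraic arcs of Theorem \ref{T1} are Roth arcs. So is almost every translate of an arbitrary arc.
\end{Proposition}

\begin{Theorem}\label{T2}
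Let $\phi$ be a Roth arc. There are $\eta_0,\delta_0>0$ with the following property. Let $f$ be a gauge, and assume either that $\eta=0$ and $c\in[0,\Delta_f]$, or that $0<\eta\le\eta_0$ and $c\in[0,\infty]$. Then the set of $s\in J$ such that $\phi(s)$ is totally irrational and
\[
\limsup_{t\to\infty}\ e^{\eta t}f(g_t\Lambda_{\phi(s)})=c
\]
has Hausdorff dimension at least $\delta_0$.
\end{Theorem}

\begin{proof}[Proof of Theorem \ref{T1} assuming Theorem \ref{T2} and Proposition \ref{P1}]
We use Dani's correspondence \cite{D}. Let $f_1(\Lambda)$ be the first minimum of $\Lambda$ for the norm $\max(|v_0|,\norm{\bar v})$, and let $f_2(\Lambda)=f_1(\Lambda^*)$, where $\Lambda^*$ is the dual lattice. Both are gauges. For the second inequality in \eqref{gauge} for $f_2$, apply Minkowski's theorem to $\Lambda^*\cap v^\perp$, which has rank $n$ and covolume $|v|$ when $v\in\Lambda$ is primitive.

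Let $c>0$ and let $t$ be large. The inequality $e^{\eta t}f_1(g_t\Lambda_y)\le c$ is equivalent to
\[
\psi_y^*(Q)\le c^{1+w}Q^{-w},\qquad Q=ce^{(1-\eta)t},\quad w=\frac{n+\eta}{1-\eta}.
\]
The dual of $g_t\Lambda_y$ consists of the vectors $(e^{-nt}q,e^t(p-qy))$. So $e^{\eta t}f_2(g_t\Lambda_y)\le c$ is equivalent to
\[
\psi_y(Q)\le c^{1+\lambda}Q^{-\lambda},\qquad Q=ce^{(n-\eta)t},\quad \lambda=\frac{1+\eta}{n-\eta}.
\]
Hence $\dir^*_w(y)$ and $\dir_\lambda(y)$ are the powers $1+w$ and $1+\lambda$ of the upper limits in Theorem \ref{T2} for $f_1$ and $f_2$. Taking $\eta=0$ gives $\gamma^*\le\Delta_{f_1}^{1+n}$ and $\gamma\le\Delta_{f_2}^{1+1/n}$, and then (A) and (B). Taking $0<\eta\le\eta_0$ gives (C) and (D). The dimension is preserved because $\phi$ is bi-Lipschitz.
\end{proof}

The rest of this section proves Proposition \ref{P1}. Fix $\eps\in(0,1)$. Given a crossing $(L,s)$, choose $i\in\{1,\dots,n\}$ with $|L_i|$ maximal. An \textbf{exception} is a non-zero $x\in\Z^N$ with $x_i=0$ and $|x[s]|<|x|^{-(n-1)-\eps/2}$.

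\begin{Lemma}\label{Lexc}
There is $A_0=A_0(n,\eps)$ such that if $B\ge(2|L|)^{A_0}$ and $\psi_{L,s}(B)<B^{-(n-1)-\eps}$, then there is an exception with $B^{1/2}\le|x|\le B^2$.
\end{Lemma}

\begin{proof}
Take $P$ witnessing the inequality, and put $x=L_iP-P_iL\neq0$. Then $|x|\le2|L|B$ and $|x[s]|<|L|B^{-(n-1)-\eps}$. So if $A_0$ is large, $x$ is an exception and $|x|\le B^2$. If $|x|<B^{1/2}$, replace $x$ by an integer multiple with length in $[B^{1/2},2B^{1/2}]$. Since $n\ge2$, this multiple satisfies $|x[s]|<2|L|B^{-(n-1)/2-\eps}$, so it is again an exception.
\end{proof}

We need Schmidt's quantitative Subspace Theorem \cite{S}. Heights of algebraic numbers and vectors are absolute multiplicative heights.

\begin{quote}
Let $l_1,\dots,l_k$ be independent linear forms in $k\ge2$ variables, of height at most $Z$, with coefficients in a number field of degree $d$. Let $0<\beta<1$. Then the $\xi\in\Z^k$ with
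\[
|l_1(\xi)\cdots l_k(\xi)|<|\det(l_1,\dots,l_k)|\,|\xi|^{-\beta},\qquad |\xi|\ge\max((k!)^{8/\beta},Z)
\]
lie in at most $(2d)^{2^{26k}\beta^{-2}}$ proper subspaces of $\Q^k$.
\end{quote}

\begin{Lemma}\label{Lint}
Let $\alpha\in\R^n$ have $\Q$-linearly independent coordinates in a number field of degree at most $d$, and let $(1,\alpha)$ have height at most $Z$, where $Z\ge2$. Then the lengths of the solutions $x\in\Z^n$ of
\[
|\alpha\cdot x|<|x|^{-(n-1)-\eps/2},\qquad |x|\ge Z,
\]
are covered by at most $W=W(n,d,\eps)$ intervals of the form $[B,B^2]$.
\end{Lemma}

\begin{proof}
We prove this for the solutions lying in a subspace $S\subset\Q^n$, by induction on $k=\dim S$, with a bound independent of $S$. The case $k=0$ is trivial. Below, $C$ and $C_1$ depend only on $n,d,\eps$.

By induction we may assume that the solutions in $S$ span $S$. Let $Y\ge Z$ be minimal such that those with $|x|\le Y$ span $S$, and choose a basis $x_1,\dots,x_k$ among them. The solutions with $|x|<Y$ lie in a proper subspace of $S$, so induction applies to them.

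Let $q$ be a non-zero $k\times k$ minor of $(x_1,\dots,x_k)$. By Cramer's rule, each non-zero $x\in S\cap\Z^n$ satisfies $qx=\sum\xi_jx_j$ with $\xi\in\Z^k$ and $Y^{-C}|x|\le|\xi|\le Y^C|x|$. The form $l(\xi)=\sum\xi_j(\alpha\cdot x_j)$ has height at most $Y^C$. The forms $l,\xi_2,\dots,\xi_k$ have determinant $\alpha\cdot x_1\ne0$, and $|\alpha\cdot x_1|\ge Y^{-C}$ by Liouville's inequality. Since $k\le n$, a solution $x\in S$ with $|x|\ge Y^{C_1}$ satisfies
\[
|l(\xi)\,\xi_2\cdots\xi_k|\le Y^C|\xi|^{-\eps/2}<|\alpha\cdot x_1|\,|\xi|^{-\eps/4},
\]
if $C_1$ is large enough. For $k=1$ this is impossible. For $k\ge2$, after increasing $C_1$, Schmidt's theorem puts these solutions in a bounded number of proper subspaces of $S$, and induction applies. The remaining range $[Y,Y^{C_1}]$ is covered by a bounded number of intervals $[B,B^2]$.
\end{proof}

\begin{Lemma}\label{Lhil}
Let $\cC\subset\mathbb{C}^n$ be an irreducible curve, defined over $\overline\Q$ and lying in no hyperplane. There are a coset $\cL=L_0+M\Z^N$ and constants $d,C$ such that, whenever $L\in\cL$, $y\in\cC$ and $L(y)=0$:
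\begin{enumerate}[(i)]
\item $[\Q(y):\Q]=d$, and $(1,y)$ has height at most $(2|L|)^C$;
\item $P(y)\ne0$ for all $P\in\Z^N\setminus\Q L$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Let $\cC^\dagger$ be the union of the Galois conjugates of $\cC$, and let $d$ be its degree. The variety $\{(L,y):y\in\cC^\dagger,\ L(y)=0\}$ is isomorphic to $\mathbb{A}^n\times\cC^\dagger$, hence irreducible over $\Q$. Its projection to $L$ is generically $d$-to-one. By the primitive element theorem there are integer polynomials $\Phi(L,z)$, $\Phi_j(L,z)$ and $R(L)\ne0$, with $\Phi$ irreducible of degree $d$ in $z$, having the following property. If $R(L)\ne0$, then $\Phi(L,\cdot)$ has degree $d$, and the hyperplane $L=0$ meets $\cC^\dagger$ in exactly $d$ distinct points, given by
\[
y_j=\Phi_j(L,z)/R(L)\quad(1\le j\le n),\qquad \Phi(L,z)=0 .
\]

By Schinzel's form of Hilbert's irreducibility theorem \cite{Sz}, there is a coset $\cL$ such that $\Phi(L,\cdot)$ is irreducible over $\Q$ for all $L\in\cL$. We may assume that $R$ does not vanish on $\cL$: choose $L_0\in\cL$ with $R(L_0)\ne0$, and multiply the modulus by $|R(L_0)|+1$. For $L\in\cL$ the $d$ points are then conjugate over $\Q$, and (i) follows from the formulas above.

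Suppose that $P\in\Z^N$ vanishes at one of these points. Then it vanishes at all of them. By B\'ezout's theorem exactly $\deg\cC$ of them lie on $\cC$, and they account for the whole intersection of the projective closure of $\cC$ with the hyperplane, each with multiplicity one. So $P/L$ has no poles on the normalisation of this projective curve, and is constant. As $\cC$ lies in no hyperplane, $P\in\Q L$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P1}]
Consider first an algebraic arc. Take $\cL$ from Lemma \ref{Lhil}, and a crossing $(L,s)$ with $L\in\cL$. Lemma \ref{Lint} applies, with $Z=(2|L|)^C$, to the vector $\alpha$ obtained from $(1,\phi(s))$ by deleting the coordinate $\phi_i(s)$. Combine it with Lemma \ref{Lexc}. For some $A_1$ independent of the crossing, the numbers $B\ge(2|L|)^{A_1}$ with $\psi_{L,s}(B)<B^{-(n-1)-\eps}$ are covered by $W$ intervals, each of length $\log8$ in the variable $\log\log B$. In this variable, every interval of length $(W+1)\log16$ contains a closed interval of length $\log2$ that misses all of them. This gives a regular number in the required range.

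Now let $\phi$ be arbitrary, and let the translation vector $z$ range over a fixed ball. Take $\cL=\Z^N$. Given $L$ and $x$, let $E_{L,x}$ be the set of $z$ for which $x$ is an exception for some crossing $(L,s)$ of $\phi+z$. Then $E_{L,x}$ lies in the image of $J\times Y$ under $(s,y)\mapsto y-\phi(s)$, where $Y$ is the set of points $y$ in a fixed ball with $L(y)=0$ and $|x(y)|<|x|^{-(n-1)-\eps/2}$. Parametrising the hyperplane by the coordinates $y_j$, $j\ne i$, shows that $Y$ has $(n-1)$-dimensional measure $O(|x|^{-n-\eps/2})$. The same bound therefore holds for the Lebesgue measure of $E_{L,x}$.

The sum of these bounds over all pairs with $|x|\ge|L|^{2(N+1)/\eps}$ is $O(\sum_L|L|^{-N-1})$, which is finite. So almost every $z$ lies in $E_{L,x}$ for only finitely many such pairs. By Lemma \ref{Lexc}, for such $z$ there is $A$ such that every $Q\ge\max(|L|,2)^A$ is $\eps$-regular for every crossing $(L,s)$. It remains to let $\eps$ run through a sequence tending to $0$.
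\end{proof}

\section{Proving Theorem 2 -- the problem in the ambient space}

From now on we fix a Roth arc, its coset $\cL=L_0+M\Z^N$, and a gauge $f$. The curve plays no role in this section. We say that $\Lambda\in X$ is \textbf{$D$-bounded} if it has a basis of vectors of length at most $D$.

\begin{Lemma}\label{Lhigh}
Let $b<\Delta_f$, and let $D$ be large in terms of $f$ and $b$. For every $D$-bounded $\Lambda$ there are $|y|\le2$ and $0\le\tau\le4\log D$ with $f(g_\tau u(y)\Lambda)>b$.
\end{Lemma}

\begin{proof}
We first reach a fixed compact set. We have $\lambda_1(\Lambda)\ge D^{-n}$, and $\Lambda$ has $O((r+D)^N)$ points of length at most $r$. Let $e^{\tau'}=D^3$ and $0<\beta<1$. Suppose that $|y|\le1$, $0\ne v\in\Lambda$ and $|g_{\tau'}u(y)v|<\beta$. Then $|v(y)|<\beta D^{-3n}\le|v|/2$, so $|v|\le4|\bar v|<4\beta D^3$. For a given $v$, the set of such $y$ therefore has measure $O(\beta D^{-3n}/|v|)$. Summing over $|v|\le D$, and over dyadic ranges above $D$, gives a total of $O(D^{1-n}+\beta^N)$. So for a small $\beta=\beta(n)$ and large $D$ there is $|y'|\le1$ with $\lambda_1(g_{\tau'}u(y')\Lambda)\ge\beta$.

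For each $\Lambda'\in X$, the set $\{g_{\tau''}u(y'')\Lambda':\tau''\ge0,\ |y''|\le1\}$ is dense in $X$, by the equidistribution of expanding horospheres \cite{KM}. It therefore meets the open set $\{f>b\}$. By compactness, the time $\tau''$ needed is bounded on $\{\lambda_1\ge\beta\}$, so we may assume $\tau''\le\log D$. Take $\Lambda'=g_{\tau'}u(y')\Lambda$, $\tau=\tau'+\tau''$ and $y=y'+e^{-N\tau'}y''$.
\end{proof}

Given $\Lambda\in X$ and $0\le\eta\le\frac1{2n}$, put
\[
G(y,\tau):=e^{\eta\tau}f(g_\tau u(y)\Lambda),\qquad G(y):=\sup_{\tau\ge0}G(y,\tau).
\]
By \eqref{gauge}, $\log G(\cdot,\tau)$ is Lipschitz with constant $C_fe^{N\tau}$. Also, for $\tau\ge0$,
\begin{equation}\label{tail}
0\ne v\in\Lambda,\ \ v(y)=0\quad\Longrightarrow\quad G(y,\tau)\le C_f|\bar v|^{1/n}e^{-\tau/(2n)}.
\end{equation}

\begin{Lemma}\label{Lamb}
There is $K=K(n)$ with the following property. Let $0<b<\Delta_f$, and let $D$ be large in terms of $f,b,M$. Let $\Lambda$ be $D$-bounded, let $\Lambda_0$ be a coset of $M\Lambda$ in $\Lambda$, let $\nu\in\R^n$ be a unit vector, and let $D^{-1}\le c\le b$. Assume that $\Lambda$ contains a non-zero vector $(0,a)$ with $C_f|a|^{1/n}\le c/2$. Then there are $|y|\le10$ and $v\in\Lambda_0$ such that
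\[
v(y)=0,\qquad 1\le|\bar v|\le D^K,\qquad \Bigl|\frac{\bar v}{|\bar v|}-\nu\Bigr|\le\frac1D,\qquad \Bigl|\log\frac{G(y)}c\Bigr|\le\frac1D .
\]
\end{Lemma}

\begin{proof}
Every point of $\R^N$ is within $NMD\le D^2$ of $\Lambda_0$. We also use an elementary fact. If two hyperplanes meet at an angle of at least $\pi/5$, then a point of the first at distance $r$ from the second is within $2r$ of their intersection.

By Lemma \ref{Lhigh}, applied with $(b+\Delta_f)/2$, and the Lipschitz bound, there is $|y_1|\le2$ such that $G>b$ on the ball of radius $D^{-4N-1}$ about $y_1$. Since $n\ge2$, there is a unit vector $\nu_1$ making an angle of at least $\pi/4$ with each of the lines $\R a$ and $\R\nu$. Choose $v_1\in\Lambda$ within $D^2$ of $D^{4N+4}(-\nu_1\cdot y_1,\nu_1)$, and let $\Pi$ be the hyperplane $v_1=0$.

Since $|v_1(y_1)|\le3D^2$, the hyperplane $\Pi$ meets the above ball, so it contains a point of length at most $3$ where $G>c$. It also meets the hyperplane $a\cdot y=0$ at a point of length at most $9$, where $G\le c/2$ by \eqref{tail}.

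Apply \eqref{tail} to $v_1$. There is $K_1=K_1(n)$ such that $G(y,\tau)\le\frac1{2D}\le\frac c2$ for all $y\in\Pi$ and $\tau\ge K_1\log D$. Hence $\log\max(G,c/2)$ is Lipschitz on $\Pi$, with constant $D^{K_2}$, where $K_2=NK_1+1$. By the intermediate value theorem there is $y_2\in\Pi$ with $|y_2|\le9$ and $G(y_2)=c$.

Choose $v\in\Lambda_0$ within $D^2$ of $D^{K_2+4}(-\nu\cdot y_2,\nu)$. Then $|v(y_2)|\le10D^2$, and the hyperplane $v=0$ meets $\Pi$ at an angle of at least $\pi/5$. So there is $y\in\Pi$ with $v(y)=0$ and $|y-y_2|\le D^{-K_2-1}$. The pair $y,v$ has the required properties, with $K=K_2+5$.
\end{proof}

\section{Proving Theorem 2 -- choosing the next crossing}

Let $\eps=\eps(n)>0$ be a small number, specified below, and put
\[
\kappa:=\frac{\eps}{2n^2N},\qquad \sigma:=\frac1{4n},\qquad F(t,s):=e^{\eta t}f(g_t\Lambda_{\phi(s)}).
\]
A \textbf{state of scale $H$} is a crossing $(L,s)$ such that $L\in\cL$, $|L|\le H^2$, the angle lies in $[\frac12H^{-\eps},2H^{-\eps}]$, and $s$ is at distance at least $1/H$ from the endpoints of $J$.

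\begin{Proposition}\label{P2}
For every $b\in(0,\Delta_f)$ there is $H_0(b)$ with the following property. Let $(L,s)$ be a state of scale $H\ge H_0(b)$, and let $Q\ge H^{2/\eps}$ be $\eps$-regular for it. Let $0\le\eta\le\frac1{2n}$ and
\[
Q^{2\eta}H^{-\kappa}\le c\le b\,Q^{\eta/2}.
\]
Then there are $\lfloor Q^{1/4}\rfloor$ states $(L^+,s^+)$ of scale $Q$ such that the points $s^+$ are within $1/Q$ of $s$, are at distance at least $Q^{-N}$ from each other, and satisfy
\begin{equation}\label{peak}
\Bigl|\log\Bigl(\frac1c\ \max_{4\log H\le t\le4\log Q}F(t,s^+)\Bigr)\Bigr|\le Q^{-\eps}.
\end{equation}
\end{Proposition}

The proof occupies this section. Constants $C$ may depend on $\phi,f,M,b$, and $H$ is large in terms of them. The symbol $o(1)$ refers to $H\to\infty$. We write $Y_1\lesssim Y_2$, or $Y_1=O^*(Y_2)$, if $|Y_1|\le Q^{K\eps}Y_2$ for some $K$ \emph{depending only on $n$}. We write $Y_1\approx Y_2$ if $Y_1\lesssim Y_2\lesssim Y_1$. In particular $C\lesssim1$. Only finitely many values of $K$ occur, and none depends on $\eps$. We fix $\eps<\frac1{100N}$ so small that $K\eps<\frac1{100n}$ for all of them.

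Let $\theta$ be the angle of $(L,s)$. We will not use that the present $L$ lies in $\cL$, so we may divide it by an integer and assume that it is primitive. Put $\ell=|\bar L|$. Then $1\le\ell\le Q^\eps$, $\theta\approx1$ and $|L'[s]|=\theta\ell\approx1$. Regularity gives
\begin{equation}\label{reg}
|P[s]|\ge\max(|P|,Q)^{-(n-1)-\eps}\qquad(P\in\Z^N\setminus\Q L,\ |P|\le Q^2).
\end{equation}
Note also that $|P|\le C|\bar P|$ whenever $P\in\Z^N$, $\bar P\ne0$ and $|P[s]|\le1$.

Let $\pi$ be the orthogonal projection of $\R^n$ onto $\bar L^\perp$, and define
\[
\Gamma:=\bigl\{\bigl(\ell Q^{n-1}P[s],\ Q^{-1}\pi\bar P\bigr):P\in\Z^N\bigr\}\subset\R\times\bar L^\perp .
\]
The projection of $\Lambda_{\phi(s)}$ along its primitive vector $(0,\bar L)$ has covolume $1/\ell$. Hence $\Gamma\cong\Z^N/\Z L$ is a unimodular lattice of rank $n$. Every $\xi\in\Gamma$ has a \textbf{lift} $P\in\Z^N$ with $|\bar P-\pi\bar P|\le\ell$, and then
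\begin{equation}\label{lift}
|P[s]|\le\frac{|\xi|}{\ell Q^{n-1}},\qquad|\bar P|\le Q|\xi|+\ell .
\end{equation}
Let $\mu_1\le\dots\le\mu_n$ be the successive minima of $\Gamma$. A non-zero $\xi$ with $|\xi|<Q^{-\eps}$ would have a lift contradicting \eqref{reg}. So $\mu_1\ge Q^{-\eps}$. By Minkowski's second theorem $\mu_n\le C\mu_1^{-(n-1)}$, and all the $\mu_j$ are $\approx1$.

The next lemma is where the small angle is used.

\begin{Lemma}\label{Lsecond}
There is a crossing $(L_2,s_2)$ with
\[
|\bar L_2|\approx Q,\qquad|s_2-s|\approx|L[s_2]|\approx Q^{-n},\qquad |L[s_2]|\,|\bar L_2|^n\le C\theta^{1/n}.
\]
\end{Lemma}

\begin{proof}
We first find $L_2\in\Z^N\setminus\Q L$ with $|\bar L_2|\approx|L_2'[s]|\approx Q$, $L_2[s]\lesssim Q^{1-n}$, and
\begin{equation}\label{quality}
|L_2[s]|\,|\bar L_2|^n\,\frac{|L'[s]|}{|L_2'[s]|}\le C\theta^{1/n}.
\end{equation}

\emph{Case 1: $\mu_1\le\theta^{1/n^2}$.} Let $P$ be a lift of a shortest vector of $\Gamma$, and let $k=\lceil\mu_1Q/\ell\rceil$. Take $L_2=P\pm kL$, with the sign chosen so that $|L_2'[s]|\ge k|L'[s]|\ge\theta\mu_1Q$. Then $|\bar L_2|\le4\mu_1Q$ and $L_2[s]=P[s]$. By \eqref{lift}, the left side of \eqref{quality} is at most $4^n\mu_1^n\le4^n\theta^{1/n}$.

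\emph{Case 2: $\mu_1>\theta^{1/n^2}$.} Now $\mu_n^n\le C\theta^{-(n-1)/n}$. We have $|\pi\phi'(s)|^2=1-\theta^2\ge\frac12$. Choose $\xi\in\Gamma$ within $n\mu_n$ of $(0,4n\mu_n\pi\phi'(s))$, and let $L_2$ be a lift of $\xi$. Then $|\xi|\le5n\mu_n$ and $L_2'[s]\ge nQ\mu_n-\ell\ge Q\mu_n$. By \eqref{lift}, the left side of \eqref{quality} is at most $C\mu_n^n\theta\le C\theta^{1/n}$.

In both cases \eqref{reg} gives $|L_2[s]|\approx Q^{1-n}$. On the interval $|s'-s|\le1/Q$ we have
\begin{equation}\label{linear}
L'[s']=(1+o(1))L'[s],\qquad L_2'[s']=(1+o(1))L_2'[s].
\end{equation}
So $L_2[\cdot]$ has a zero $s_2$ with $s_2-s=-(1+o(1))L_2[s]/L_2'[s]$, and $L[s_2]=(1+o(1))(s_2-s)L'[s]$. The lemma follows from \eqref{quality}.
\end{proof}

Define $T$ and $\rho$ by
\[
\rho=e^{nT}|L[s_2]|=e^{-T}|\bar L_2|.
\]
Then $e^T\approx Q$ and $\rho\approx1$. Moreover $\rho^N\le C\theta^{1/n}$, so
\begin{equation}\label{rho}
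\rho^{1/n}\le CH^{-2\kappa}.
\end{equation}
Put $\Lambda:=g_T\Lambda_{\phi(s_2)}$. For $P\in\Z^N$ let $\widehat P:=(e^{nT}P[s_2],e^{-T}\bar P)$ be the corresponding vector of $\Lambda$. In particular $\widehat L_2=(0,a)$ with $|a|=\rho$.

Lift a basis of $\Gamma$ whose vectors have length at most $n\mu_n$. This gives a basis $L,P_1,\dots,P_n$ of $\Z^N$ with $|\bar P_j|\lesssim Q$, and with $P_j[s]$ and $P_j[s_2]$ both $O^*(Q^{1-n})$. Subtracting $O^*(Q)$ copies of $L$ from each $P_j$, we obtain
\begin{equation}\label{basis}
|P_j|\lesssim Q,\qquad P_j[s]\lesssim Q^{1-n},\qquad|P_j[s_2]|\le|L[s_2]| .
\end{equation}
Hence the basis $\widehat L,\widehat P_1,\dots,\widehat P_n$ of $\Lambda$ consists of vectors of length $O^*(1)$.

The following lemma says that the curve near $s_2$ imitates the whole $n$-parameter family $u(y)\Lambda$.

\begin{Lemma}\label{Lshadow}
Let $|y|\le10$. There are $\lfloor Q^{1/4}\rfloor$ points $s_3$, at mutual distances $\gtrsim Q^{-n-1/2}$, with the following properties. Each satisfies $|s_3-s|\le2|s_2-s|$ and $L[s_3]=(1+o(1))L[s_2]$. For each there are $U\in SL_N(\Z)$ with $U\equiv I\pmod M$ and $h\in SL_N(\R)$ with $|h-I|\lesssim Q^{-\sigma}$, such that
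\begin{equation}\label{shadow}
g_Tu(\phi(s_3))\,UP=h\,u(y)\widehat P\qquad\text{for all }P\in\Z^N .
\end{equation}
\end{Lemma}

\begin{proof}
Put $\omega_j=P_j[s]$ and $\chi_j(s')=P_j[s']/L[s']$. For $r=s'-s$ with $0<|r|\le2|s_2-s|$, Taylor's formula gives
\[
P_j[s']=\omega_j+rP_j'[s]+O^*(r^2Q),\qquad L[s']=rL'[s]\,(1+O^*(|r|)).
\]
Since $|r|Q\lesssim Q^{-1}$, it follows that
\[
\chi_j(s')=\frac{\omega_j}{L[s']}+\frac{P_j'[s]}{L'[s]}+O^*(Q^{-1}).
\]
We use the parameter $\zeta=1/L[s']-1/L[s_2]$, and recall that $|L[s_2]|\approx Q^{-n}$. By \eqref{linear}, each $\zeta$ with $|\zeta|\le4Q^{n-1/4}$ corresponds to a point $s'$ in the above range. For these points
\begin{equation}\label{param}
\frac{L[s']}{L[s_2]}=1+O^*(Q^{-1/4}),\qquad\Bigl|\frac{ds'}{d\zeta}\Bigr|\approx Q^{-2n},
\end{equation}
and, in vector notation,
\begin{equation}\label{wind}
\chi(s')=\chi(s_2)+\zeta\omega+O^*(Q^{-1}).
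\end{equation}

We show that this line winds densely around a torus. If $m\in\Z^n$ and $0<|m|\le Q^\sigma$, then \eqref{reg}, applied to $\sum m_jP_j$, gives $|m\cdot\omega|\gtrsim Q^{-(n-1)(1+\sigma)}$. Thus
\begin{equation}\label{nonres}
Q^{n-1/2}|m\cdot\omega|\gtrsim Q^{1/4}.
\end{equation}
By Mahler's transference theorem \cite[Ch.~VIII]{C}, there is $C_n$ with the following property: if the polar of a symmetric convex body $\mathcal B\subset\R^n$ contains no non-zero integer point, then $C_n\mathcal B+\Z^n=\R^n$. By \eqref{nonres} this applies to
\[
\mathcal B=\{\zeta\omega+z\;:\;|\zeta|\le Q^{n-1/2}/(C_nM),\ |z|\le Q^{-\sigma}\}.
\]
So when $\zeta$ runs over any interval of length $2Q^{n-1/2}$, the points $\zeta\omega$ are $CQ^{-\sigma}$-dense in $\R^n/M\Z^n$.

We have $\widehat L(y)=e^{nT}L[s_2]\,(1+O^*(Q^{-1}))$, and so $|\widehat L(y)|\approx1$. Put $\chi_j^*=\widehat P_j(y)/\widehat L(y)=O^*(1)$. For each $i=1,\dots,\lfloor Q^{1/4}\rfloor$, density and \eqref{wind} give a point $s_3$ with parameter $|\zeta-3iQ^{n-1/2}|\le Q^{n-1/2}$, and a vector $k\in M\Z^n$, such that
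\[
|\chi(s_3)-k-\chi^*|\le CQ^{-\sigma}.
\]
By \eqref{param} these points are separated as claimed. By \eqref{basis} and \eqref{wind}, $|k|\lesssim Q^{3/4}$.

Define $U$ by $UL=L$ and $UP_j=P_j-k_jL$, and define $h$ by \eqref{shadow}. Then $h$ acts as follows:
\begin{align*}
\bigl(\widehat L(y),\ e^{-T}\bar L\bigr)&\longmapsto\bigl(e^{nT}L[s_3],\ e^{-T}\bar L\bigr),\\
\bigl(\widehat L(y)\chi_j^*,\ e^{-T}\bar P_j\bigr)&\longmapsto\bigl(e^{nT}L[s_3]\,(\chi_j(s_3)-k_j),\ e^{-T}(\bar P_j-k_j\bar L)\bigr).
\end{align*}
We have $e^{nT}L[s_3]=\widehat L(y)+O^*(Q^{-1/4})$ and $e^{-T}|k_j|\ell\lesssim Q^{-1/4}$. So each vector on the left moves by $O^*(Q^{-\sigma})$. These vectors have length $O^*(1)$ and determinant $\pm1$. Therefore $|h-I|\lesssim Q^{-\sigma}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P2}]
Put $c'=ce^{-\eta T}$. Since $Q^{1/2}\le e^T\le Q^2$, we have $H^{-\kappa}\le c'\le b$. Choose $D$ with $Q^{2\eps}\le D\lesssim1$ such that $\Lambda$ is $D$-bounded. Then $c'\ge1/D$, and $C_f|a|^{1/n}\le c'/2$ by \eqref{rho}. Choose a unit vector $\nu$ with $\nu\cdot\phi'(s)=Q^{-\eps}$.

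Apply Lemma \ref{Lamb} with the level $c'$ and the coset $\Lambda_0=\{\widehat P:P\in\cL\}$. It gives a point $y$ and a vector $v=\widehat P$, with $P\in\cL$ and $|\bar v|\approx1$. Apply Lemma \ref{Lshadow} to this $y$. For each resulting $s_3$, put $L^+=UP\in\cL$.

\medskip
\noindent\underline{The new state.} Since $v(y)=0$, equation \eqref{shadow} gives
\[
e^{nT}L^+[s_3]=O^*(Q^{-\sigma}),\qquad |e^{-T}\bar L^+-\bar v|\lesssim Q^{-\sigma}.
\]
So $|\bar L^+|\approx Q$, and $\bar L^+/|\bar L^+|$ is within $2Q^{-2\eps}$ of $\nu$. Hence on $|s'-s|\le1/Q$ the derivative of $L^+[\cdot]$ is $(1+o(1))Q^{-\eps}|\bar L^+|$. It follows that $L^+[\cdot]$ has a zero $s^+$ with $|s^+-s_3|\lesssim Q^{-N-\sigma}$, and that $(L^+,s^+)$ is a state of scale $Q$. The points $s^+$ are within $1/Q$ of $s$ and are $Q^{-N}$-separated. Moreover $L[s^+]=(1+o(1))L[s_2]$, and
\begin{equation}\label{close}
g_T\Lambda_{\phi(s^+)}=h^+u(y)\Lambda,\qquad|h^+-I|\lesssim Q^{-\sigma},
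\end{equation}
where $h^+=u\bigl(e^{NT}(\phi(s^+)-\phi(s_3))\bigr)h$.

It remains to prove \eqref{peak}. Define $\tau_1$ by $C_f(2|\bar v|)^{1/n}e^{-\tau_1/(2n)}=\frac1{2D}$. Then $\tau_1>0$ and $e^{\tau_1}\lesssim1$, so $4\log H<T<T+\tau_1<4\log Q$.

\medskip
\noindent\underline{Times $4\log H\le t\le T$.} The lattice $g_t\Lambda_{\phi(s^+)}$ contains the vector $(e^{nt}L[s^+],e^{-t}\bar L)$, whose length is at most $2\rho+H^{-2}$. By \eqref{gauge} and \eqref{rho},
\[
F(t,s^+)\le Ce^{\eta T}H^{-2\kappa}\le c/2 .
\]

\noindent\underline{Times $t=T+\tau$ with $\tau\ge\tau_1$.} The lattice contains the vector $(0,e^{-t}\bar L^+)$, whose length is at most $2e^{-\tau}|\bar v|$. So $F(t,s^+)\le e^{\eta T}/(2D)\le c/2$. Likewise $G(y,\tau)\le c'/2$ by \eqref{tail}. Hence the supremum defining $G(y)$ is attained on $[0,\tau_1]$.

\medskip
\noindent\underline{Times $t=T+\tau$ with $0\le\tau\le\tau_1$.} Here $|g_\tau h^+g_{-\tau}-I|\le e^{N\tau_1}|h^+-I|\lesssim Q^{-\sigma}$. By \eqref{close} and \eqref{gauge},
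\[
F(t,s^+)=\bigl(1+O^*(Q^{-\sigma})\bigr)\,e^{\eta T}G(y,\tau).
\]
Since $|\log(G(y)/c')|\le Q^{-2\eps}$ and $e^{\eta T}c'=c$, the three ranges together give \eqref{peak}.
\end{proof}

\section{Proving Theorem 2 -- finishing the inductive construction}

Let $A$ be the constant in the definition of a Roth arc for our $\eps$. Put
\[
A':=\frac{2A}{\eps},\qquad\eta_0:=\frac{\kappa}{4A'},\qquad\delta_0:=\frac1{5NA'}.
\]
These numbers do not depend on $f$. Every state of scale $H\ge2$ has an $\eps$-regular number $Q\in[H^{2/\eps},H^{A'}]$. If $0\le\eta\le\eta_0$, then $Q^{2\eta}\le H^{\kappa/2}$ and $Q^{\eta/2}\ge H^\eta$. So Proposition \ref{P2} applies with a level $c_j$ and a bound $b_j\in(0,\Delta_f)$ as soon as
\begin{equation}\label{allowed}
H\ge H_0(b_j),\qquad H^{-\kappa/2}\le c_j\le b_jH^{\eta}.
\end{equation}

\noindent\underline{The levels.} Let $\eta$ and $c$ be as in Theorem \ref{T2}. If $\eta=0$, take $c_j=b_j\in(0,\Delta_f)$ with $c_j\to c$. If $\eta>0$, take $b_j=\Delta_f/2$ and $c_j\in(0,\infty)$ with $c_j\to c$. Each fixed pair $(c_j,b_j)$ satisfies \eqref{allowed} for all large $H$. By choosing $H_1$ large and repeating each pair finitely many times, we may assume that \eqref{allowed} holds for every $j\ge1$ and every $H\ge H_1^{2^{j-1}}$.

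\medskip
\noindent\underline{The first state.} Let $s_0$ be the midpoint of $J$, and let $\nu$ be a unit vector with $\nu\cdot\phi'(s_0)=H_1^{-\eps}$. Choose $L\in\cL$ within $NM$ of $H_1(-\nu\cdot\phi(s_0),\nu)$. Then $L[s_0]=O(1)$, while $L'[s']=(1+o(1))H_1^{1-\eps}$ for $|s'-s_0|\le H_1^{-1/2}$. So $L[\cdot]$ has a zero in this interval, and for large $H_1$ we get a state of scale $H_1$.

\medskip
\noindent\underline{The tree.} This state forms generation $1$. To each state of generation $j$ apply Proposition \ref{P2}, with the level $c_j$ and a regular $Q$ as above. Call the resulting states its children. Along an infinite branch $(L_j,s_j)_{j\ge1}$, the scales satisfy
\[
H_j^{2/\eps}\le H_{j+1}\le H_j^{A'},
\]
so $H_j\ge H_1^{2^{j-1}}$ and the construction can always be continued. The points $s_j$ converge to a limit $s\in J$, and
\begin{equation}\label{limit}
|s-s_j|\le2H_j^{-2/\eps}.
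\end{equation}
Let $E$ be the set of all these limits.

\medskip
\noindent\underline{The upper limit.} For $t\le4\log H_{j+1}$ we have $e^{Nt}|s-s_{j+1}|\le2H_{j+1}^{4N-2/\eps}$, which tends to $0$. By \eqref{gauge} and \eqref{peak},
\begin{equation}\label{blocks}
\max_{4\log H_j\le t\le4\log H_{j+1}}F(t,s)=(1+o(1))\,c_j\qquad(j\to\infty).
\end{equation}
These time intervals cover a half-line, so $\limsup_{t\to\infty}F(t,s)=c$.

\medskip
\noindent\underline{Total irrationality.} If $\phi(s)$ lay on a rational hyperplane, then \eqref{gauge} would give $F(t,s)=O(e^{-t/(2n)})$. The left side of \eqref{blocks} would be $O(H_j^{-2/n})$, contradicting $c_j\ge H_j^{-\kappa/2}$.

\medskip
\noindent\underline{The dimension.} Define a probability measure $\mu$ on $E$ by dividing the mass of each state equally among its children. A state of generation $j\ge2$ and scale $H_j$ has mass at most $H_j^{-1/5}$. Siblings have the same scale $H$ and are $H^{-N}$-separated. By \eqref{limit}, limits of branches through two different siblings are more than $\frac12H^{-N}$ apart.

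Let $s\in E$ have scales $(H_j)$, and let $\frac12H_{j+1}^{-N}\le r<\frac12H_j^{-N}$ with $j\ge2$. Every point of $E$ within distance $r$ of $s$ then descends from the same state of generation $j$ as $s$. Hence
\[
\mu([s-r,s+r])\le H_j^{-1/5}\le H_{j+1}^{-1/(5A')}\le(2r)^{\delta_0}.
\]
By the mass distribution principle, $\dim_HE\ge\delta_0$. This completes the proof of Theorem \ref{T2}, and with it that of Theorem \ref{T1}. \qed

\end{document}
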